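# Uniqueness of ground states on the sphere beyond the symmetry-breaking threshold

Claude

*Autonomous unpublished manuscript*

**Abstract.** The optimizers of the subcritical Gagliardo–Nirenberg–Sobolev and logarithmic Sobolev inequalities on $\mathbb S^n$ are constant up to an explicit value of a parameter and nonconstant beyond it. We prove that beyond this threshold they are unique up to rotations and scalar multiples, for all $n\ge2$ and all exponents $1<q<2^*$. For $q\ge2$ they are nondegenerate and form one analytic branch. We also prove uniqueness and nondegeneracy of Dirichlet ground states on spherical caps of every radius. The proof compares two solutions through Pohozaev functions whose weight is built from the solutions themselves.

## 1. Introduction

Let $n\ge2$ and $1<q<2^*$, where $2^*=2n/(n-2)$, or $2^*=\infty$ if $n=2$. Put $p=q-1$. Integrals on $\mathbb S^n$ use the uniform probability measure. Define
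$$\mathcal E(u)=\frac{\|u\|_q^2-\|u\|_2^2}{q-2}\quad(q\ne2),\qquad \mathcal E(u)=\int u^2\log\frac{|u|}{\|u\|_2}\quad(q=2).$$
For $\Lambda>0$, let $C(\Lambda)$ be the smallest constant such that
$$\mathcal D(u):=\|\nabla u\|_2^2+C(\Lambda)\|u\|_q^2-\Lambda\,\mathcal E(u)\ge0\qquad\text{for all real }u\in H^1(\mathbb S^n).\tag{1}$$
For $q>2$ this is the sharp inequality $\|\nabla u\|_2^2+\lambda\|u\|_2^2\ge\mu(\lambda)\|u\|_q^2$ with $\lambda=\Lambda/(q-2)$. Nonnegative optimizers, suitably normalized, solve
$$-\Delta u=F(u),\qquad F(u)=\Lambda\,\frac{u^p-u}{p-1}\quad(p\neq1),\qquad F(u)=\Lambda u\log u\quad(p=1).\tag{2}$$
We call them ground states. Uniqueness of ground states was proved by Kwong [K] on $\mathbb R^n$, and by Mancini and Sandeep [MS] on hyperbolic space of dimension at least three. We settle the corresponding problem on the sphere.

### Previous results

- **Up to the threshold.** For $\Lambda\le n$, one has $C(\Lambda)=0$ and the optimizers are constant. See Bakry–Émery [BE], Bidaut-Véron–Véron [BV] and Beckner [Be]. Frank [F] proved sharp quartic stability at $\Lambda=n$ for $q>2$.
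- **Beyond the threshold.** For $\Lambda>n$ the optimizers are nonconstant. Dolbeault, Esteban and Laptev [DEL] obtained concavity, bounds and asymptotics for the best constant. Bou Dagher and Dolbeault [BD] study the associated phase transitions and give a detailed description for $n=1$.
- **Bifurcation.** For $p>1$, Brezis and Li [BL] determined the local shape of the branch leaving $u=1$ at $\Lambda=n$. Global bifurcation gives many axially symmetric solutions for large $\Lambda$ [JLX]. Some higher branches contain degenerate solutions [BCP].
- **Caps.** Pohozaev arguments give uniqueness of positive radial Dirichlet solutions under restrictions on the radius or the linear term; see [KL, SW2]. Large caps can carry many positive radial solutions [BP, BW].

Perturbation methods address $\Lambda$ near $n$ or very large (compare [G] for the Neumann problem). To my knowledge, uniqueness and nondegeneracy for all $\Lambda>n$ were not known in any dimension $n\ge2$.

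### New results

Fix a pole $o\in\mathbb S^n$ and let $\theta$ be the distance to $o$. A *decreasing solution* is a nonnegative, nonconstant $C^2$ solution that is a nonincreasing function of $\theta$.

The *Morse index* of a solution $u\geq 0$ is the negative index of the form
$$\mathcal Q_u(\varphi)=\int\big(|\nabla\varphi|^2-F'(u)\varphi^2\big)$$
on Lipschitz functions with compact support in $\{u>0\}$. The support condition matters only for $p<1$, when $u$ may vanish.

**Theorem 1.** *Let $n\ge2$, $1<q<2^*$ and $\Lambda>n$.*

*(a) Equation (2) has exactly one decreasing solution $U_\Lambda$.*

*(b) Every nonnegative solution $u\not\equiv0$ of Morse index at most one is a rotation of $U_\Lambda$.*

*(c) Equality holds in (1) exactly on $\mathcal M=\{c\,U_\Lambda\circ O:\ c\in\mathbb R,\ O\in SO(n+1)\}$.*

*(d) If $q\ge2$, then $U_\Lambda>0$, and the kernel of $-\Delta-F'(U_\Lambda)$ is the $n$-dimensional space of infinitesimal rotations of $U_\Lambda$. Moreover, $U_\Lambda$ and $C(\Lambda)$ are real analytic in $\Lambda\in(n,\infty)$.*

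In particular, for $q\ge2$ the phase transition at $\Lambda=n$ is the only one.

**Theorem 2.** *Let $n\ge2$ and $2<q<2^*$. Let $\Omega=\{\theta<\theta_*\}$ with any $\theta_*\in(0,\pi)$, and let $\lambda>-\lambda_1(\Omega)$. Then*
$$-\Delta u+\lambda u=u^p,\quad u>0\ \text{ in }\Omega,\qquad u=0\ \text{ on }\partial\Omega\tag{3}$$
*has exactly one decreasing solution. Its linearized Dirichlet operator has trivial kernel. Up to scalar multiples, it is the only minimizer of $(\|\nabla u\|_2^2+\lambda\|u\|_2^2)/\|u\|_q^2$ on $H_0^1(\Omega)$.*

Section 7 gives applications to Perelman's entropy, to optimal Schrödinger potentials, and to stability in (1).

### Method

Our starting point is the argument of Shioji, Tanaka and Watanabe [STW] for annuli in $\mathbb S^3$, which builds on [SW1, SW2]. They compare two solutions through their quotient and through Pohozaev functions with a free weight. The weight is an explicit function of the radius, chosen to produce a sign.

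We keep this scheme, but let the weight depend on the two solutions and their derivatives. For $p\geq 1$, the required sign then follows from the convexity of $u^{-(p-1)/2}$ (or $-\log u$ if $p=1$) as a function of $\cos\theta$. No information about the number of intersections of the solutions is needed.

## 2. Reduction to decreasing solutions

**Lemma 3.** *Inequality (1) has a nonnegative optimizer $u\not\equiv0$. Every such optimizer has a positive multiple that is a $C^2$ solution of (2) of Morse index at most one.*

*Proof.* If $\|u\|_q=1$, then $\mathcal E(u)\le\varepsilon\|\nabla u\|_2^2+C_\varepsilon$ for every $\varepsilon>0$. This is trivial for $q>2$. It follows from interpolation for $q<2$, and from the Jensen and Sobolev inequalities for $q=2$. Compact embedding therefore gives an optimizer, which we replace by its absolute value.

For $q\ne2$, put $\lambda=\Lambda/(q-2)$ and $\mu=\lambda-C(\Lambda)$. The Euler–Lagrange equation is
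$$-\Delta u+\lambda u=\mu\|u\|_q^{2-q}u^p .$$
The numbers $\mu$ and $\lambda$ have the same sign: test with $u$ if $q>2$, and use $C(\Lambda)\ge0$ if $q<2$. So we can normalize $\mu\|u\|_q^{2-q}=\lambda$, which gives (2). For $q=2$, normalize $\Lambda\log\|u\|_2=-C(\Lambda)$. Subcritical elliptic regularity gives $u\in C^2$.

For admissible $\varphi$ with $\int u^p\varphi=0$, the second variation of $\mathcal D$ at $u$ equals $2\mathcal Q_u(\varphi)$. Thus $\mathcal Q_u\ge0$ on a hyperplane. ∎

For $p\ge1$, nonnegative solutions $u\not\equiv 0$ are positive by the strong maximum principle; for $p=1$ use Vázquez's version [V].

The next proof adapts Pacella's reflection argument for convex nonlinearities [P].

**Lemma 4.** *Let $\Lambda>n$. A nonnegative solution $u\not\equiv0$ of (2) of Morse index at most one is decreasing about some pole.*

*Proof.* For a unit vector $e$, let $u_e$ be the reflection of $u$ in $e^\perp$, and put $w=u-u_e$. Suppose $w$ takes both signs on $\{x\cdot e>0\}$. Since $w$ is odd under the reflection, both sets $E_\pm=\{w>0,\ \pm x\cdot e>0\}$ are nonempty.

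The functions $\varphi_\pm=(w-\varepsilon)_+\mathbf 1_{E_\pm}$ are admissible and have disjoint supports. Test $-\Delta w=F(u)-F(u_e)$ with them and let $\varepsilon\downarrow0$. Since $|F'(u)|u^2$ is bounded, dominated convergence gives
$$\mathcal Q_u(\varphi_\pm)\longrightarrow\int_{E_\pm}\big(F(u)-F(u_e)-F'(u)w\big)w<0 .$$
The sign holds because $F''(t)=\Lambda p\,t^{p-2}>0$. This contradicts the index bound.

So $w$ has one sign on $\{x\cdot e>0\}$. Put $\xi=\int xu$. Then
$$\xi\cdot e=\int_{\{x\cdot e>0\}}(x\cdot e)\,w,$$
so $w\ge0$ on this hemisphere whenever $\xi\cdot e\ge0$. Taking $e=(x-y)/|x-y|$, we get $u(x)\ge u(y)$ whenever $\xi\cdot x\ge\xi\cdot y$.

Finally, $u$ is not constant. Indeed $F'(1)=\Lambda>n$, so the solution $1$ has index at least $n+2$. ∎

**Lemma 5.** *The quotient in Theorem 2 has a minimizer, and every minimizer is a multiple of a decreasing solution of (3).*

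*Proof.* By compactness and the strong maximum principle, minimizers exist and are multiples of solutions $u$ of (3). We use polarization, as in [BWW].

Extend $u$ by zero, take $e\cdot o>0$, and let $H=\{x\cdot e>0\}$. Define $\tilde u=\max(u,u_e)$ on $H$ and $\tilde u=\min(u,u_e)$ elsewhere. Then $\tilde u\in H_0^1(\Omega)$ has the same Dirichlet integral and the same $L^2$ and $L^q$ norms as $u$. So it is a minimizer and solves (3).

On the connected set $\Omega\cap H$ we have $\tilde u\ge u$. Equality holds on the nonempty subset whose reflection lies outside $\Omega$. The strong maximum principle gives $\tilde u=u$ on $\Omega\cap H$, so $u\ge u_e$ on $H$. Hence $u(x)\ge u(y)$ whenever $x\cdot o>y\cdot o$, and continuity completes the proof. ∎

## 3. The shape of a decreasing solution

From now on, "on the sphere" means (2) with $\Lambda>n$, and "on a cap" means (3). To treat both, write
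$$F(u)=\frac{\kappa u^p-\Lambda u}{p-1}.$$
On the sphere $\kappa=\Lambda$, with $F=\Lambda u\log u$ if $p=1$. On a cap $\kappa=p-1$ and $\Lambda=(p-1)\lambda$. Set
$$\gamma=\frac{p-1}2,\quad \ell=\Lambda-n,\quad \sigma=2-(n-2)\gamma,\quad b=\frac{\sigma}{n+2},\quad a=\gamma+b=\frac{2p}{n+2}.$$
The assumption $1<q<2^*$ says exactly that $a>0$ and $b>0$. We will use
$$2+\gamma-3b=(n-1)a,\qquad 2+2\gamma-2b=na,\qquad 2+3\gamma-b=(n+1)a.\tag{4}$$

Let $z=-\cos\theta$ and $s=1-z^2$. Primes on functions of $z$ denote $d/dz$. A decreasing solution satisfies
$$su''-nzu'+F(u)=0.\tag{5}$$
Its positivity set $I$ is either $[-1,z_*)$ or $[-1,1]$; in the second case put $z_*=1$.

The function $u$ is smooth on $I$, including at the poles, because a smooth even function of $\theta$ near $0$ is a smooth function of $\cos\theta$. Differentiating (5) gives
$$su'''-(n+2)zu''+(F'(u)-n)u'=0.\tag{6}$$
This is a linear elliptic equation for $-u'\ge0$, viewed as a radial function on a domain in $\mathbb S^{n+2}$. By the strong maximum principle, $u'<0$ on all of $I$. On a cap, $u$ is $C^2$ up to $z_*$, and $u'(z_*)<0$ by Hopf's lemma.

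On $I$ define
$$v=-\frac{u'}u>0,\qquad g=vu^{-\gamma},\qquad r=\frac{g'}g=\frac{v'}v+\gamma v,\qquad V=\kappa u^{p-1}.$$
Since $(u^{-\gamma})'=\gamma g$, the sign of $r$ describes the convexity of $u^{-\gamma}$.

By (5), $F(u)/u=s(v'-v^2)-nzv$. Also $V=\Lambda+2\gamma F(u)/u$ and $(F(u)/u)'=-vV$. Hence
$$V=\Lambda+2\gamma\big(s(v'-v^2)-nzv\big),\tag{7}$$
$$s(v''-2vv')-(n+2)zv'+2zv^2+(V-n)v=0.$$
In the last equation substitute (7), $v'=v(r-\gamma v)$ and $v''=v(r'+r^2-3\gamma rv+2\gamma^2v^2)$. With the notation $\mathcal Th=sh'-(n+2)zh$, the result is
$$\mathcal Tr=-\ell-\sigma zv+sr\big((2+\gamma)v-r\big).\tag{8}$$
The definition of $r$ also gives
$$\mathcal Tv=sv(r-\gamma v)-(n+2)zv.\tag{9}$$

Now put
$$X=s^{n/2+1}u'',\qquad Y=s^{n/2+1}u^2vr=(1+\gamma)s^{n/2+1}u'^2-uX .$$
By (6) and (8),
$$X'=s^{n/2}(F'(u)-n)|u'|,\qquad Y'=-s^{n/2}u^2v\,(\ell+\sigma zv).\tag{10}$$
Both $X$ and $Y$ vanish at $z=-1$. On a cap, $Y(z_*)>0$. On the sphere,
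$$X\to0\quad\text{and}\quad Y\to0\qquad\text{as }z\uparrow z_*.\tag{11}$$
To see this, note that $\sqrt s\,u'=u_\theta\to0$, because $z_*$ corresponds to a minimum of $u\in C^2(\mathbb S^n)$. Moreover $X=s^{n/2}(nzu'-F(u))$, and either $s\to0$ or $u\to0$.

**Lemma 6.** *(i) If $\ell\le0$ or $\sigma+\gamma\ell>0$, then $r>0$ on $(-1,z_*)$. In particular, this holds whenever $p\ge1$.*

*(ii) If $\ell>0$ and $\sigma+\gamma\ell\le0$, then $r\le0$ and $z_*\le0$.*

*Proof.* Suppose first that $\ell>0$. At an interior critical point of $Y$ we have $\sigma zv=-\ell$, so $z<0$. Since $(zv)'=v(1+zr-\gamma zv)$, at such a point
$$Y''=-s^{n/2}u^2v^2\,(\sigma+\gamma\ell+\sigma zr).\tag{12}$$

Let $\sigma+\gamma\ell>0$. The endpoint values of $Y$ are nonnegative. So if $Y\le0$ somewhere in $(-1,z_*)$, then $Y$ has a nonpositive interior minimum. There $zr\ge0$, and (12) gives $Y''<0$, a contradiction.

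Let $\sigma+\gamma\ell\le0$. Then $p<1$, so we are on the sphere and (11) applies. At a positive interior maximum of $Y$ we would have $zr<0$, and hence $Y''>0$. Therefore $Y\le0$. If $z_*>0$, then $Y'<0$ on $[0,z_*)$, and (11) gives $Y(0)>0$. So $z_*\le0$.

Finally suppose $\ell\le0$, and put $h=r-bv$. By (8), (9) and (4),
$$\mathcal Th=-\ell+s\big(-h^2+(n-1)avh+nab\,v^2\big).$$
With $\omega=\exp\int_{-1}^z(h-(n-1)av)$, this becomes
$$(s^{n/2+1}\omega h)'=s^{n/2}\omega\,(-\ell+nab\,sv^2)>0.$$
Integrating from $-1$ gives $r>bv>0$. ∎

## 4. The comparison identity

For a decreasing solution $u$ and a weight $M(z)$, define
$$P_u[M]=-(sM'-nzM)'+(p+1)(svM)'-VM.$$
Up to normalization, this is a Pohozaev function of the form used in [STW]. For instance, when $F=u^p-\lambda u$,
$$\frac{u^2P_u[M]}{2(p+1)}=M\Big(\frac{su'^2}2+\frac{u^{p+1}}{p+1}\Big)-\frac{sM'+(n-2)zM}2\,uu'-\Big(\lambda M+\frac{(sM'-nzM)'}{p+1}\Big)\frac{u^2}2 .$$
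For computations we eliminate $V$ by (7), which gives
$$P_u[M]=-sM''+\big((n+2)z+(p+1)sv\big)M'+(2svr-2\sigma zv-\ell)M.\tag{13}$$

Let $u_1,u_2$ be decreasing solutions of the same problem. Let $z_0$ be the smaller of their endpoints $z_*$. A bar denotes the average over the two solutions; for example, $\bar v=(v_1+v_2)/2$ and $\bar P=(P_{u_1}+P_{u_2})/2$. We treat two situations together.

- **Two solutions.** Put $W=u_1'u_2-u_1u_2'$, $t=u_1/u_2$ and $D=\frac{\kappa}{2\gamma}(t^\gamma-t^{-\gamma})$. If $\gamma=0$, put $D=\kappa\log t$.
- **Linearization** (for $p\ge1$). Let $u_1=u_2=u$, and let $\phi$ be a radial element of the kernel of $-\Delta-F'(u)$, with the Dirichlet condition on a cap. Put $W=\phi'u-\phi u'$ and $D=\kappa\phi/u$.

In both situations the goal is $D\equiv0$. The equations give
$$sW'-nzW=-(u_1u_2)^{1+\gamma}D.\tag{14}$$
Set $K=W/(u_1u_2)^{1+\gamma}$. Then (14) and differentiation of $D$ give
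$$sK'-nzK-(p+1)s\bar vK=-D,\qquad D'=\bar VK.$$
Consequently
$$\bar P[K]=0.\tag{15}$$

**Lemma 7.** *Let $M>0$ be smooth on $[-1,z_0)$, and suppose $B:=\bar P[M]/M>0$ on $(-1,z_0)$. Put*
$$\chi=K/M,\qquad A=s^{n/2}(u_1u_2)^{1+\gamma}M^2,\qquad \Phi=sA\chi\chi'.$$
*If $\chi\to0$ or $\liminf\Phi\le0$ as $z\uparrow z_0$, then $D\equiv0$.*

*Proof.* Substituting $K=\chi M$ in (15) and using (13) gives $(sA\chi')'=AB\chi$. Hence
$$\Phi'=A(s\chi'^2+B\chi^2)\ge0,\qquad\Phi(-1)=0.$$
So both $\Phi$ and $\chi^2$ are nonnegative and nondecreasing. If $\chi\not\equiv0$, both are bounded away from zero near $z_0$, contrary to the hypothesis. Thus $W\equiv0$, and (14) gives $D\equiv0$. ∎

We use the weights
$$M=(g_1g_2)^{\alpha/2}(u_1u_2)^{-\beta/2},\qquad R:=M'/M=\alpha\bar r+\beta\bar v .$$
By (13),
$$B=-\mathcal TR+sR\big((2+2\gamma)\bar v-R\big)+2s\,\overline{rv}-2\sigma z\bar v-\ell.$$
Inserting (8) and (9), we obtain
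$$\begin{aligned}B={}&(\alpha-1)\ell+\big((\alpha-2)\sigma+(n+2)\beta\big)z\bar v\\&+s\Big[\alpha\,\overline{r^2}+\big(2-\alpha(2+\gamma)-\beta\big)\overline{rv}+\beta\gamma\,\overline{v^2}+R\big((2+2\gamma)\bar v-R\big)\Big].\end{aligned}$$
Write $\rho=(r_1-r_2)/2$ and $\eta=(v_1-v_2)/2$, so that
$$\overline{r^2}=\bar r^2+\rho^2,\qquad\overline{rv}=\bar r\bar v+\rho\eta,\qquad\overline{v^2}=\bar v^2+\eta^2.$$
We need three choices of $(\alpha,\beta)$.

For $(\alpha,\beta)=(1,b)$, using (4),
$$B=s\Big[\rho^2+b\gamma\eta^2+a\big((n-1)\bar r\bar v-\rho\eta\big)+(n+1)ab\,\bar v^2\Big].\tag{16}$$
For $(\alpha,\beta)=(2,0)$,
$$B=\ell+s\Big[r_1\big((1+\gamma)v_2-r_2\big)+r_2\big((1+\gamma)v_1-r_1\big)\Big].\tag{17}$$
For $(\alpha,\beta)=(1,0)$,
$$B=s\rho^2-\gamma s\rho\eta+\big((2+\gamma)s\bar r-\sigma z\big)\bar v.\tag{18}$$

## 5. The case $q\ge2$

**Proposition 8.** *Let $p\ge1$. On the sphere, and on each cap, there is at most one decreasing solution. Its linearized operator has no nonzero radial kernel element.*

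*Proof.* Take $(\alpha,\beta)=(1,b)$. By Lemma 6, $r_1,r_2>0$. Hence $|\rho|<\bar r$ and $|\eta|<\bar v$. Since $n\ge2$ and $\gamma\ge0$, formula (16) gives $B>0$.

On the sphere, $\chi$ and $M$ are smooth on $[-1,1]$, so $\Phi(1)=0$.

On a cap, put $d=z_*-z$. Near the boundary, $u_i$ is comparable to $d$ and $\phi=O(d)$, so $D$ is bounded. By (14), $(s^{n/2}W)'=O(d^{p+1})$. Since $W(z_*)=0$, we get $W=O(d^{p+2})$ and $K=O(d)$. Also
$$M=\sqrt{v_1v_2}\,(u_1u_2)^{-a/2}\to\infty,$$
so $\chi\to0$.

In either case Lemma 7 gives $D\equiv0$. This means $u_1=u_2$ in the first situation and $\phi=0$ in the second. ∎

**The nonradial kernel.** Let $\varphi$ lie in the kernel of the linearized operator. Let $\varphi_k(\theta)$ be its coefficient along a spherical harmonic of degree $k\ge1$ on $\mathbb S^{n-1}$. Then
$$-(\varphi_k)_{\theta\theta}-(n-1)\cot\theta\,(\varphi_k)_\theta+\frac{k(k+n-2)}{\sin^2\theta}\varphi_k=F'(u)\varphi_k .$$
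The function $\psi=-u_\theta=-u'\sin\theta$ solves this equation with $k=1$. It has simple zeros at the poles in the domain, where $\varphi_k$ also vanishes. It is positive elsewhere, including at the boundary of a cap. So $h=\varphi_k/\psi$ is $C^1$ on the closed interval, and
$$(\sin^{n-1}\theta\;\psi^2h_\theta)_\theta=(k-1)(k+n-1)\sin^{n-3}\theta\;\psi^2h .$$
Multiply by $h$ and integrate. The boundary terms vanish, so $h=0$ for $k\ge2$ and $h$ is constant for $k=1$.

On a cap, this constant is zero by the Dirichlet condition. On the sphere, the products of $\psi$ with the $n$ harmonics of degree one span exactly the infinitesimal rotations of $u$.

Together with Lemma 5 and Proposition 8, this **proves Theorem 2**. ∎

## 6. The case $1<q<2$

Here $-\frac12<\gamma<0$ and $\ell>0$. Two solutions might now have different supports.

**Proposition 9.** *If $0<p<1$ and $\Lambda>n$, then (2) has at most one decreasing solution.*

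*Proof.* It suffices to show $D\equiv0$ on $[-1,z_0)$. Then $u_1=u_2$ on $[-1,z_0]$, and if $z_0<1$ both vanish from $z_0$ onward.

**Case A: $\sigma+\gamma\ell>0$.** Consider either solution. Since $F''>0$, the function $F'(u)$ is strictly decreasing in $z$. By (10) and (11), $X$ increases from $0$ and then decreases to $0$. Thus $u''>0$ on $(-1,z_*)$, and
$$(1+\gamma)v-r=\frac{u''}{uv}>0.$$
Lemma 6 gives $r>0$. So $B>0$ for $(\alpha,\beta)=(2,0)$, by (17).

Put $T=1/v$ and $\tau=r/v$, so that $T'=\gamma-\tau$. Since $K=(v_2-v_1)(u_1u_2)^{-\gamma}$, we have
$$\chi=T_1-T_2,\qquad\chi'=\tau_2-\tau_1.$$
If $u_i(z_0)=0$, convexity gives $0<T_i\le z_0-z$. There are three possibilities.

*Both solutions are positive at $z_0$.* Then $z_0=1$ and $\Phi(1)=0$.

*Both vanish at $z_0$.* Then $\chi\to0$.

*Exactly one vanishes*, say $u_1(z_0)=0<u_2(z_0)$. Then $\chi<0$ near $z_0$. We have $Y=s^{n/2+1}u'^2\tau$ and $Y'=-s^{n/2}u'^2(\ell T+\sigma z)$. Since $|u_1'|$ decreases, integrating and using (11) gives
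$$\tau_1(z)\le\big(\sigma+\ell(z_0-z)\big)\,s(z)^{-n/2-1}\int_z^{z_0}s(\zeta)^{n/2}\,d\zeta .$$
If $z_0<1$, the right side tends to $0$, whereas $\tau_2(z_0)>0$. If $z_0=1$, it tends to $\sigma/(n+2)=b$, whereas (8) at $z=1$ gives
$$\tau_2(1)=b+\frac{\ell\,T_2(1)}{n+2}>b.$$
In both cases $\chi'>0$ near $z_0$, so $\Phi<0$ there.

Lemma 7 therefore applies in all three possibilities.

**Case B: $\sigma+\gamma\ell\le0$.** By Lemma 6, each solution has $z_*\le0$ and $r\le0$. Put $\nu=\sigma/(2+\gamma)>0$, and note that
$$n-\nu=\frac{2(n-1)(1+\gamma)}{2+\gamma}>0.$$
For either solution define
$$m=sr-\nu z,\qquad Z=s^{(n-\nu)/2}u^2v\,m.$$
Using (8) and $(u^2v)'/(u^2v)=r-(2+\gamma)v$, we find
$$Z'=s^{(n-\nu)/2}u^2v\Big(\nu(n-\nu)\frac{z^2}s-\ell-\nu\Big).$$
The last factor is strictly decreasing on $(-1,0)$. Also $Z(-1)=0$, and $Z\to0$ at $z_*$ because $Y\to0$ and $u^2v=-uu'\to0$. Hence $Z>0$ on $(-1,z_*)$, and so
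$$\nu z/s<r\le0.\tag{19}$$

Take $(\alpha,\beta)=(1,0)$. Since $m_1,m_2>0$, we have $|s\rho|=|m_1-m_2|/2<\bar m$. By (18),
$$B\ge(2+\gamma-|\gamma|)\,\bar m\bar v>0 .$$

By (19), each $r_i$ is bounded near $z_0$. Since $g_i'=r_ig_i$, the functions $g_i$, $1/g_i$ and $g_i'$ are bounded there. So are $f_i=u_i^{-\gamma}$ and $f_i'=\gamma g_i$. Therefore
$$\chi=\frac{f_1g_2-f_2g_1}{\sqrt{g_1g_2}}$$
and $\chi'$ are bounded near $z_0$. Finally, $A=s^{n/2}u_1'u_2'\to0$. Thus $\Phi\to0$, and Lemma 7 applies. ∎

**Proof of Theorem 1.** Lemmas 3 and 4 give a decreasing solution, and Propositions 8 and 9 give its uniqueness. This proves (a), and (b) follows from Lemma 4.

For (c), let $u\not\equiv0$ be an optimizer. Then $|u|$ is also an optimizer, so it is a multiple of a rotation of $U_\Lambda$. On the connected open set $\{|u|>0\}$, the function $u/|u|$ belongs to $H^1_{\rm loc}$ and takes only the values $\pm1$. It is therefore constant, and $u\in\mathcal M$. Conversely, an optimizer exists, so by invariance every element of $\mathcal M$ gives equality.

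For (d), the kernel was found in Section 5. The map $(\Lambda,u)\mapsto\Delta u+F(u)$ is real analytic on positive radial $C^{2,1/2}$ functions. Its $u$-derivative at $U_\Lambda$ is Fredholm of index zero and, by Proposition 8, injective. The implicit function theorem gives a local analytic branch of solutions.

The condition $u_\theta/\sin\theta<0$ on $[0,\pi]$ is open among radial $C^2$ functions. So the branch consists of decreasing solutions, and by (a) it is $\Lambda\mapsto U_\Lambda$. The identity $\mathcal D(U_\Lambda)=0$ then shows that $C(\Lambda)$ is analytic. ∎

**An explicit case.** Let $1<q<2$ and $k=2/(2-q)$. The function $w=(x\cdot e)_+^k$ satisfies
$$-\Delta w=k(k+n-1)w-k(k-1)w^p .$$
By Theorem 1, for $\Lambda=2(k+n-1)$ the optimizers of (1) are exactly the functions $c\,(x\cdot e)_+^k$. This value of $\Lambda$ is the borderline $\sigma+\gamma\ell=0$ between Cases A and B.

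## 7. Applications

**Corollary 10.** *For every $0<\tau<1/(2n)$, the minimizer of Perelman's entropy $\mathcal W(g,\cdot,\tau)$ on the unit round sphere is unique up to rotations.*

*Proof.* Write $u^2$ for the probability density proportional to $e^{-f}$. The entropy [Pe] is then
$$\mathcal W(g,f,\tau)=4\tau\|\nabla u\|_2^2-2\mathcal E(u)+\text{const},$$
with $q=2$. Apply Theorem 1(c) with $\Lambda=1/(2\tau)$. ∎

The next result determines the equality cases in the sharp eigenvalue estimate of [DEL, Theorem 1], in the range where constant potentials are not optimal.

**Corollary 11.** *Let $t>n/2$ and $m>n(t-1)/2$. Among potentials $\mathcal V\ge0$ with $\|\mathcal V\|_t=m$, the minimizer of $\lambda_1(-\Delta-\mathcal V)$ on $\mathbb S^n$ is unique up to rotations.*

*Proof.* Put $q=2t/(t-1)$. By [DEL, §2.2], the best constant $\mu(\lambda)$ is continuous, increasing and unbounded, and equals $\lambda$ for $\lambda\le n/(q-2)=n(t-1)/2$. So $\mu(\lambda)=m$ for some $\lambda>n/(q-2)$. For an $L^2$-normalized first eigenfunction $\psi\ge0$,
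$$\lambda_1(-\Delta-\mathcal V)\ge\|\nabla\psi\|_2^2-m\|\psi\|_q^2\ge-\lambda .$$
Equality requires that $\psi$ be an optimizer of (1) with $\Lambda=(q-2)\lambda$, and that $\mathcal V=m(\psi/\|\psi\|_q)^{q-2}$. Every such potential attains the bound. Now apply Theorem 1(c). ∎

**Corollary 12.** *For $2<q<2^*$ and $\Lambda>n$, there is $c=c(n,q,\Lambda)>0$ such that*
$$\mathcal D(u)\ge c\,\operatorname{dist}_{H^1}(u,\mathcal M)^2\qquad\text{for all }u\in H^1(\mathbb S^n).$$

*Proof.* We follow Bianchi and Egnell [BiE]. Put $U=U_\Lambda$ and $L=-\Delta-F'(U)$. The form
$$\tfrac12\mathcal D''(U)[\varphi,\varphi]=\mathcal Q_U(\varphi)+\Lambda\frac{(\int U^p\varphi)^2}{\int U^q}$$
is nonnegative, and it is a compact perturbation of $\|\varphi\|_{H^1}^2$. A null vector satisfies $L\varphi\in\mathbb RU^p$. Since $LU=-\Lambda U^p$, it lies in $\mathbb RU+\ker L$, which is the tangent space $T_U\mathcal M$ by Theorem 1(d). So the form is coercive on the $H^1$-orthogonal complement of $T_U\mathcal M$.

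Suppose the claim fails. Then there are $u_j\notin\mathcal M$ with $\|u_j\|_{H^1}=1$ and $\mathcal D(u_j)/\operatorname{dist}(u_j,\mathcal M)^2\to0$. In particular $\mathcal D(u_j)\to0$. By compact embedding and Theorem 1(c), a subsequence converges in $H^1$ to a nonzero point of $\mathcal M$.

Choose nearest points in $\mathcal M$, then rotate and rescale. We may thus assume $u_j=U+\varphi_j$, with $\varphi_j\perp T_U\mathcal M$ and $\|\varphi_j\|_{H^1}=\operatorname{dist}(u_j,\mathcal M)\to0$. Since $\mathcal D$ is $C^2$ near $U$, Taylor's formula contradicts coercivity. ∎
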